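# The dual of a hyperspherical variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ben-Zvi, Sakellaridis and Venkatesh expect a bijection between the anomaly-free hyperspherical varieties of a reductive group $G$ and those of its Langlands dual $G^\vee$. We construct such a bijection over $\mathbb C$, for every $G$ and for all hyperspherical varieties induced from a connected subgroup, and we prove that it is an involution. No polarization is needed. For cotangent bundles the construction contains the dual group of Knop and Schalke.

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb C$. A spherical $G$-variety $X$ has a dual group, which maps to $G^\vee$ and commutes with a certain $\mathrm{SL}_2$. This goes back to Gaitsgory–Nadler [GN] and Sakellaridis–Venkatesh [SV], and it was established in general by Knop–Schalke [KS]. The construction is one-sided: it turns a variety into a subgroup, and the subgroup does not determine the variety.

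A symmetric picture was proposed by Ben-Zvi, Sakellaridis and Venkatesh [BZSV]. They replace $T^*X$ by a *hyperspherical* Hamiltonian variety $M$. Such a variety is given by a reductive subgroup $H\subseteq G$, a commuting $\mathfrak{sl}_2$-triple, and a symplectic $H$-module $S$. They expect [BZSV, §5.3] that the anomaly-free ones come in dual pairs $(G,M)\leftrightarrow(G^\vee,M^\vee)$. Their conjectures on periods and $L$-functions are statements about these pairs.

For polarized $M$, a candidate for $M^\vee$ is given in [BZSV, §4]. Further duals have been proposed for certain Whittaker models [GW], for symplectic representations [MWZ], and for simple groups [TWZ]. The last paper singles out the search for a general rule as a fundamental open problem.

In this paper we construct the duality. We attach two combinatorial objects to $M$. The *inner datum* $D(M)$ records the weights of $H$ on the tangent space at the base point, and it determines $M$. The *outer datum* $D^\vee(M)$ records the local structure of $M$ over the divisors of $M/\!/G$. It is an object of the same kind, but for $G^\vee$. Our main result (Theorems 8.5 and 9.2) is that there is a unique hyperspherical $G^\vee$-variety $M^\vee$ with
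$$D(M^\vee)=D^\vee(M),\qquad\text{and that}\qquad M^{\vee\vee}\cong M .$$
In particular, if $H^\vee\subseteq G^\vee$ denotes the subgroup belonging to $M^\vee$, then
$$M/\!/G\cong\mathfrak h^\vee/\!/H^\vee\qquad\text{and}\qquad M^\vee/\!/G^\vee\cong\mathfrak h/\!/H .$$

Our setting differs from that of [BZSV] in two respects. First, we assume that $H$ is connected. Second, we use the anomaly condition of [BDFRT]. It is slightly weaker than the one in [BZSV, Def. 5.1.2], and the stronger condition is not preserved by the duality (Remark 10.3). We prove nothing about periods or sheaves.

The proof plays two localizations against each other. One passes to the local model at a closed orbit, the other to the fixed points of a torus. The duality exchanges them, as one would expect from three-dimensional mirror symmetry or, for tori, from Gale duality. As in [SV] and [KS], the explicit computations take place in ranks one and two. No general classification of hyperspherical varieties is used. The geometric tools are due to Losev [Lo1, Lo2, Lo3]. The idea of restricting repeatedly to the kernel of a weight comes from Knop's algorithm for symplectic representations [Kn3].

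Sections 3–5 introduce the two data. Sections 6 and 7 show that they obey the same combinatorial rules. The dual variety is constructed in Section 8, and biduality is proved in Section 9. In Section 10 we compare $(T^*X)^\vee$ with the constructions of [KS] and [BZSV]; twisted cotangent bundles are not included in this comparison. There we also determine the one dual for a simple group which could not be computed in [TWZ].

## 2. Notation

The ground field is $\mathbb C$. We fix a maximal torus $T\subseteq G$, with root system $\Phi$ and Weyl group $W$. We identify $\mathfrak g^*$ with $\mathfrak g$ and $\mathfrak t^*$ with $\mathfrak t^\vee$. The character group of $A$ is $\Xi(A)$.

All subspaces of $\mathfrak t$ and $\mathfrak t^*$ are rational, and we often use one letter for a subtorus and its Lie algebra. Thus a subspace $F\subseteq\mathfrak t^*$ is a subtorus of $T^\vee$, and its annihilator $F^\perp$ is a subtorus of $T$. Pointwise stabilizers in $W$ are written $W(F)$ and $W(A)$.

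A subtorus $A\subseteq T$ gives rise to two connected reductive groups. The first is $G^A:=Z_G(A)/A$. The second, $G\langle A\rangle$, is generated by $A$ and the derived group of the centralizer of $A^\perp\subseteq\mathfrak g^*$. Their maximal tori are $T/A$ and $A$, and their Weyl groups are $W(A)$ and $W(A^\perp)$. The Langlands dual of $G^A$ is $G^\vee\langle A^\perp\rangle$.

For $0\ne\chi\in\Xi(A)$ put $[\chi]:=e^\chi+e^{-\chi}$. The character of a self-dual virtual $A$-module is written as a combination $\tau$ of these symbols. The zero weight is always discarded, also after restriction. The sum of the coefficients is $\deg\tau$. We write $\tau_E$ for the part of $\tau$ lying in a subspace $E$, and $\tau^\Gamma$ for the part which is trivial on a subgroup $\Gamma\subseteq A$. A weight is *minuscule* if it pairs to $0$ or $\pm1$ with every coroot.

## 3. Hyperspherical varieties

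A *triple* $(H,e,S)$ consists of a reductive subgroup $H\subseteq G$, a possibly zero $\mathfrak{sl}_2$-triple $(e,h,f)$ centralized by $H$, and a symplectic $H$-module $S$. Its *model* is the Hamiltonian $G$-variety
$$M=G\times^HV,\qquad V=S\oplus(\mathfrak g_e\cap\mathfrak h^\perp),\qquad \mu[g,(s,y)]=g\,(f+y+\mu_S(s)).$$
See [Lo3, §2.1]. Every hyperspherical variety in the sense of [BZSV] is a model [BZSV, Thm. 3.6.1]. Models of conjugate triples are identified. We put
$$\mathcal T:=V-\mathfrak h=S+\mathfrak g_e-2\mathfrak h .\tag{3.1}$$
This is a self-dual virtual $H$-module. For $x=[1,v]$ its restriction to $G_x$ is $T_xM-\mathfrak g$.

A model is *coisotropic* if $\mathbb C(M)^G$ is Poisson commutative. It is *anomaly-free* if $\mathcal T$ has even Dynkin index for every homomorphism $\mathrm{SL}_2\to H$, where $\mathbb C^2$ has index $1$. It suffices to check this for the root subgroups. An equivalent condition is that $\pi_4(H)\to\pi_4(\mathrm{Sp}(T_{[1,0]}M))$ vanishes [BDFRT, §4.1 and App. B].

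**3.1. Definition.** In this paper, a *hyperspherical variety* is a coisotropic, anomaly-free model for which $H$ and the generic stabilizer are connected.

**3.2. Theorem** (Losev [Lo1, Lo2, Lo3]). *Let $M$ be a model.*

*i) Let $Gx$ be a closed orbit and let $\xi$ be the semisimple part of $\mu(x)$. Then there is a model $M_x$ for $G_\xi$, with triple $(G_x,e_x,S_x)$, which is isomorphic to the cross-section $\mu^{-1}(\mathfrak g_\xi)$ in saturated analytic neighborhoods of the base point and of $x$. The moment maps differ by $\xi$, and the germs of $M_x/\!/G_\xi$ and $M/\!/G$ agree.*

*ii) Let $M$ be coisotropic. Then there are a subspace $\mathfrak c\subseteq\mathfrak t^*$ and a group $W_M\subseteq N_W(\mathfrak c)/W(\mathfrak c)$ such that $M/\!/G=\mathfrak c/W_M$ over $\mathfrak t^*/W$. The map $M\to M/\!/G$ is equidimensional.*

The virtual module (3.1) of $M_x$ is the restriction of $\mathcal T$. So $M_x$ is anomaly-free if $M$ is. It also inherits coisotropy and the generic stabilizer.

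**3.3. Lemma.** *Let $M$ be an anomaly-free model and let $x\in M$ be generic. Then $Gx$ is closed, $\mu(x)$ is semisimple, and $L:=G_{\mu(x)}$ satisfies $[L,L]\subseteq G_x\subseteq L$. Moreover, $\mathcal T|_{G_x}+\mathfrak l$ is a trivial module of dimension $2\dim L/G_x+c$ with $c\ge0$, and $c=0$ if and only if $M$ is coisotropic.*

*Proof.* Take a closed orbit $Gx$ over the open Luna stratum and put $K=G_x$. Then $V_x=V_x^K\oplus V'$, where $V'$ is self-dual and has only constant invariants. So, as a $K^\circ$-module, $V'$ is a sum of distinct symplectic irreducibles without invariants. These are standard representations of symplectic factors [Kn2]. Each of them would produce an odd index, so $V'=0$.

Hence $\mathfrak k$ is an ideal of $\mathfrak g_\xi$. A Slodowy slice in $\mathfrak g_\xi/\mathfrak k$ contains regular semisimple elements. After moving $x$ we may therefore assume that $e_x=0$ and that $\mathfrak g_\xi/\mathfrak k$ is abelian. The assertions follow with $c=\dim S_x$. ∎

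For hyperspherical $M$ we take $L$ to be the centralizer of $\mathfrak c$. Then $T_0:=\mathfrak c^\perp$ is a maximal torus of the generic stabilizer. We put $d(M):=\operatorname{rk}H-\dim T_0$.

**3.4. Lemma.** *Let $M$ be a coisotropic model and let $\xi$ be generic in a subspace $F\subseteq\mathfrak c$. Let $x$ lie in the closed orbit over $\xi$, with $\mu(x)_s=\xi$. Then $G_x^\circ\subseteq G\langle F^\perp\rangle$.*

*Proof.* The space $F$ is central in $\mathfrak g_\xi$, and a neighborhood of $\xi$ in $F$ maps into a single Luna stratum. Its elements are therefore the semisimple parts of the moments of points of $V_x^{G_x}$. All of these have the same restriction to $\mathfrak g_x$. So $F$ vanishes on $\mathfrak g_x$. ∎

**3.5. Lemma.** *Let $M$ be hyperspherical with $\dim\mathfrak c=1$. Then either $G=L$ and $M=T^*\mathbb G_m$, or $M$ appears in Table 1.*

*Proof.* Suppose that $V=V_1\oplus V_2$ and that $V_1$ has a non-constant invariant. Then $V/\!/H\to V_1/\!/H$ is a map of normal curves with a section, hence an isomorphism. Since generic orbits are closed, $V_2=0$.

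If $e\ne0$, this gives $V=\mathbb Ce$, which is row 1. If $e=0$ and $H\ne G$, then $S=0$ and $G/H$ is an affine homogeneous spherical variety of rank one. By [Ak] it is $\mathbb G_m$ or appears in rows 2–8.

Let $H=G$. Then $S$ is irreducible, or $S=U\oplus U^*$ with $U$ irreducible. In the second case all symmetric powers of $U$ are irreducible. So $G$ is transitive on $\mathbb P(U)$, which gives rows 9 and 10. In the first case [Kn2, Table 1] gives rows 11–16 and the following modules:
$$\mathrm{SL}_2\otimes\mathrm{SO}_{2n+1},\quad \mathrm{Sp}_{2n}\otimes\mathrm{SO}_3,\quad \mathrm{SL}_2\otimes\mathsf G_2,\quad \Lambda^3_0\mathbb C^6,\quad S^3\mathbb C^2.$$
The first four have an anomaly. The last has a disconnected generic stabilizer. ∎

The degree of the generating invariant shows that $W_M=1$ in rows 9 and 10, and that $W_M=\{\pm1\}$ in all other rows.

**3.6. Proposition.** *Let $M$ be hyperspherical. Then $W_M$ is generated by reflections, and every closed orbit has a connected stabilizer.*

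*Proof.* Let $W'\subseteq W_M$ be the subgroup generated by reflections. The map $\mathfrak c/W'\to\mathfrak c/W_M$ is étale in codimension one. By equidimensionality, its pull-back to $V$ is étale outside a subset of codimension two, and so it splits. The resulting map $V\to\mathfrak c/W'$ is $H$-invariant because $H$ is connected. Thus $W'=W_M$.

Let $x$ and $\xi\in\mathfrak c$ be as in Theorem 3.2, and put $K=G_x$. The model $M^\circ$ of $(K^\circ,e_x,S_x)$ is hyperspherical. Since the generic stabilizer is connected, the map $V_x/\!/K^\circ\to V_x/\!/K$ has degree $|\pi_0K|$. This degree is the index of $W_{M^\circ}$ in the reflection group $(W_M)_\xi$. A reflection lies in $W_{M^\circ}$ if the stabilizers over generic points of its mirror are connected. So we may assume that $\xi$ is generic in a mirror.

Suppose that $K\ne K^\circ$. Then $W_{M^\circ}=1$ and $G_\xi\ne L$. By Lemmas 3.4 and 3.5, $K^\circ$ contains $[G_\xi,G_\xi]$, and $S_x=U\oplus U^*$ is as in row 9 or 10. So $K$ is generated by $K^\circ$ and a central element $z$ of $G_\xi$, and $z$ negates the quadratic invariant of $S_x$. This forces $U\cong U^*$. Hence $U$ is a standard symplectic module, $S_x=U\otimes\mathbb C^2$, and $z$ acts by a reflection of $\mathbb C^2$. A long root subgroup and $z$ then define a homomorphism $\mathrm{SL}_2\times\mathbb Z\to H$ for which
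$$T_xM=\mathbb C^2\otimes(1\oplus\mathrm{sgn})\oplus R\oplus R^*$$
with some module $R$.

Pull this module back to a quaternionic bundle along $S^4\times S^1\to B\mathrm{SL}_2\times B\mathbb Z\to BH$. Since $BH$ is simply connected, the map factors up to homotopy through $(S^4\times S^1)/S^1\simeq S^4\vee S^5$. The component of the bundle in $\widetilde{KSp}(S^5)=\mathbb Z/2$ vanishes because $M$ is anomaly-free. On the other hand, $R\oplus R^*$ contributes nothing to it, since $\widetilde K(S^5)=0$. The summand $\mathbb C^2\otimes1$ contributes nothing either, while $\mathbb C^2\otimes\mathrm{sgn}$ contributes the generator by Bott periodicity. This is a contradiction. ∎

## 4. Localization

From now on $M$ is hyperspherical. It is called *full* if $\operatorname{rk}H=\operatorname{rk}G$, and *free* if its generic stabilizer is trivial.

A *chart* of $M$ is a subspace $F\subseteq\mathfrak t^*$ together with a lift $F\to M/\!/G$ of $F\to\mathfrak t^*/W$. A *cochart* is a subtorus $A\subseteq T$ together with a connected component $Z$ of its fixed point set. Both can be restricted, and $W$ acts on both. We usually denote them just by $F$ and $A$.

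**4.1. Lemma.** *The maximal charts are the $W$-conjugates of $\mathfrak c\to\mathfrak c/W_M$. The maximal cocharts form one $W$-orbit, and each is given by a maximal torus $T_H$ of $H$ for a suitable base point. The stabilizers in $W$ induce $W_M$ and the Weyl group $W_H$, respectively. The maximal extensions of a chart $F$ form one orbit of $W(F)$, and those of a cochart $A$ form one orbit of $W(A)$.*

*Proof.* The fiber product $F\times_{M/\!/G}\mathfrak c$ maps onto $F$ and lies in the union of the graphs of the elements of $W$. This gives the assertions on charts. The component $Z$ meets the zero section $G/H$ in a single orbit of $Z_G(A)$. So the assertions on cocharts follow from the conjugacy of maximal tori. ∎

Given a chart $F$, take $x$ as in Lemma 3.4. Let $M_F$ be the model of $(G_x,e_x,S_x)$ for the group $G\langle F^\perp\rangle$. It is hyperspherical by Proposition 3.6.

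Given a cochart $A\subseteq T_H$, write $M^A$ for the $G^A$-variety $Z$. It is the model of $(Z_H(A)/A,e,S^A)$. It is anomaly-free because $\mathcal T-\mathcal T^A$ has the form $R+R^*$. By [Lu], the map $Z/\!/G^A\to M/\!/G$ is finite, and closed orbits of $Z$ lie in closed orbits of $M$. Centralizers of tori in connected groups are connected. So $M^A$ is hyperspherical by Lemma 3.3 and Proposition 3.6.

The following facts are immediate from Theorem 3.2.

- The charts of $M_F$ correspond to the charts of $M$ which extend $F$. The cocharts of $M^A$ correspond to the cocharts of $M$ which extend $A$.
- A chart of $M^A$ induces a chart of $M$, and a cochart of $M_F$ induces a cochart of $M$.
- For a chart $F$ of $M^A$ we have $(M^A)_F=(M_F)^A$.

A *frame* is a cochart $A$ for which $M^A$ is free, together with a maximal chart of $M^A$. The latter induces a chart $F=A^\perp$ of $M$. Charts and cocharts which come from frames are called *saturated*.

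**4.2. Lemma.** *i) A chart $F$ is saturated if and only if $M_F$ is full.*

*ii) The frames with a given cochart $A$ form one orbit of $W(A)$. The frames with a given chart $F$ correspond to the maximal cocharts of $M_F$ and form one orbit of $W(F)$.*

*iii) Given a frame $(A,F)$, a subtorus of $A$ is saturated for $M$ if and only if it is saturated for $M_F$.*

*Proof.* Let $\xi\in F=A^\perp$ be generic. Then $G_\xi\cap Z_G(A)=T$. By Lemma 3.4, a frame is the same as a $T$-orbit of $A$-fixed points $x$ with $\mu(x)=\xi$ and $Gx$ closed. The points of the closed orbit over $\xi$ with $\mu(x)_s=\xi$ form one $G_\xi$-orbit. Its $A$-fixed points, if there are any, form one orbit of $N_{G_\xi}(T)$. This proves i) and ii). Part iii) holds because a variety and its local models have the same generic stabilizer. ∎

Thus frames set up a bijection between the saturated subtori of $T_H$ modulo $W_H$ and the saturated subspaces of $\mathfrak c$ modulo $W_M$.

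## 5. The inner and the outer datum

Let $A\subseteq T$ be a subtorus. Choose a principal $\mathfrak{sl}_2$-triple $(e,h,f)$ of $Z_G(A)$. Let $Q\subseteq G$ be its centralizer and let $\nu$ be the character of $A$ on $\mathfrak g_e$.

**5.1. Definition.** A *datum* for $G$ is a subtorus $A\subseteq T$ with a virtual character $\tau$, subject to two conditions. First, the weights with positive coefficient in $\tau$ are primitive; they are called *polar*. Second, every line $E$ of weights has one of the following types.

| type | $\tau_E$ | $\nu_E$ | roots |
|---|---|---|---|
| O | $0$ | $0$ | none |
| A | $[\lambda]$ | $0$ or $[\lambda]$ | none |
| W | $-[\sigma]$ | $[\sigma]$ | $\pm\sigma$ |
| D | $0$ | $2[\sigma]$ | $\pm\sigma$ |
| Q | $[\sigma]$ | $3[\sigma]$ | $\pm\sigma$ |
| T | $2[\varepsilon]-[2\varepsilon]$ | $k[\varepsilon]+[2\varepsilon]$, $0\le k\le2$ | $\pm2\varepsilon$ |

The last column defines the *roots* of the datum, and the weights $\pm\varepsilon$ are its *half-roots*. The type of a line is determined by $(A,\tau)$.

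A maximal cochart of $M$ defines the *inner datum* $D(M):=(T_H,\tau)$, where $\tau$ is the character of $\mathcal T$. For $A\subseteq T_H$, and for a frame $(A,F)$, respectively, we have
$$D(M^A)=(T_H/A,\tau^A),\qquad D(M_F)=(A,\tau|_A).\tag{5.1}$$

**5.2. Lemma.** *i) The element $e$ of $M$ is principal in $Z_G(T_H)$, and $S^{T_H}=0$.*

*ii) $\deg\tau=d(M)-|\Phi_L^+|$.*

*iii) $D(M)$ is a datum, and its roots are the roots of $H$.*

*iv) A subtorus of codimension one in $T_H$ is saturated if and only if it is the kernel of a polar weight.*

*Proof.* The model $M^{T_H}$ is coisotropic with trivial inducing subgroup. So $\dim V^{T_H}\le\operatorname{rk}G-\operatorname{rk}H$, which gives i). Hence the zero weight of $\mathcal T$ has multiplicity $\operatorname{rk}G-2\operatorname{rk}H$. Now ii) follows from $\dim\mathcal T=2\dim\mathfrak c-\dim L$.

For the rest we may assume $\operatorname{rk}H=1$, by (5.1). Then $\deg\tau\le1$. If $H$ is a torus, we get type O or A. Otherwise the non-trivial summands of $V$, if there are any, have dimensions $2$, $3$, $4$, $5$, $2+2$, $2+3$ or $3+3$. The cases $2$ and $2+3$ have an anomaly. The cases $4$ and $5$ have disconnected generic stabilizers. A summand of dimension $3$ lies in $\mathfrak g_e$ by i). This leaves the types W, D, Q and T. The generic stabilizer is finite exactly for the types A, Q and T. It is then trivial, so the polar weights are primitive. ∎

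We turn to the outer datum. First let $\dim\mathfrak c=1$, and let $\lambda$ generate the character group of $\mathfrak c\subseteq T^\vee$. Let $\mathfrak u^\vee\subseteq\mathfrak g^\vee$ be the sum of the positive weight spaces of $\mathfrak c$. Table 1 gives its decomposition under a principal $\mathfrak{sl}_2$ of $L^\vee$, and this determines $\nu$.

- In rows 1–3, $\mathfrak u^\vee$ has a single weight $\sigma$.
- In rows 4–8, $T_0$ is the kernel of a short root. The weights of $\mathfrak u^\vee$ are $\varepsilon=\lambda$ and $2\varepsilon$.
- In rows 9–16, $T_0$ is the kernel of a minuscule highest weight of $S$. The only weight of $\mathfrak u^\vee$ is $\lambda$. In rows 11–16 we put $\sigma=\lambda$.

We define $\tau^\vee(M)$ to be the character which Definition 5.1 prescribes for the type listed in Table 1. For $M=T^*\mathbb G_m$ we put $\tau^\vee(M)=0$.

**5.3. Definition.** The *outer datum* of $M$ with respect to a maximal chart is $D^\vee(M):=(\mathfrak c,\tau^\vee)$. Here $\tau^\vee:=\sum_F\tau^\vee(M_F)$, where $F$ runs through the hyperplanes of $\mathfrak c$.

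Only finitely many hyperplanes contribute, and $\tau^\vee$ is $W_M$-invariant. For every subspace $F\subseteq\mathfrak c$ we have
$$D^\vee(M_F)=(\mathfrak c/F,(\tau^\vee)^F).\tag{5.2}$$
By Lemma 4.1, the restriction $\tau^\vee|_F$ is well defined for every chart $F$.

**5.4. Lemma.** *i) $D^\vee(M)$ is a datum for $G^\vee$. For each of its roots $\sigma$ there is an $\mathfrak{sl}_2$-triple $(e_\sigma,h_\sigma,f_\sigma)$ in $\mathfrak q$ with $h_\sigma\in\mathfrak c$ and with $e_\sigma$, $f_\sigma$ of weights $\pm\sigma$. The roots form a root system with Weyl group $W_M$.*

*ii) A hyperplane of $\mathfrak c$ is saturated if and only if it is the kernel of a polar weight.*

*iii) $\tau^\vee(M)=\tau^\vee(M^{T_0})$, where $M^{T_0}$ belongs to the frame with chart $\mathfrak c$.*

*Proof.* Let $\dim\mathfrak c=1$ first. Table 1 shows that $\nu$ is as required. In a row with a root $\sigma$, consider a simple factor of $\mathfrak g^\vee$ which is not contained in $\mathfrak l^\vee$. It meets $\mathfrak l^\vee$ in a maximal Levi subalgebra, and its $\sigma$-weight space contains a trivial $\mathfrak{sl}_2$-module. So it meets $\mathfrak q$ in a copy of $\mathfrak{sl}_2$. The diagonal of these copies gives the triple.

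The variety $M$ is full exactly in rows 4–16, which gives ii). The variety $M^{T_0}$ is again in row 1 if $M$ is. It is $T^*\mathbb G_m$ in rows 2 and 3, and $T^*(\mathrm{SO}_3/\mathrm{SO}_2)$ in rows 4–8. In rows 9–16 it is $T^*\mathbb C$ or $T^*\mathbb C^2$. This gives iii).

In general, apply this to $M_F$ for each hyperplane $F$. The reflections $s_\sigma$ are exactly the reflections in $W_M$, so they generate it. They permute the roots, and each $h_\sigma$ is integral. ∎

## 6. Groups of rank two

In a datum with $A=T$, the character $\nu$ is the sum of the roots of $G$. So only the types O, A, W, and T with $k=0$ occur. Such a datum is determined by its set $P$ of polar weights. Its roots are $\Phi\setminus P$, and its character is
$$\tau_P=\sum_{\chi\in P/\pm}m_\chi[\chi]-\sum_{\alpha\in(\Phi\setminus P)/\pm}[\alpha],$$
where $m_\chi=2$ if $2\chi\in\Phi$, and $m_\chi=1$ otherwise. This applies to the inner datum of a full variety. It also applies to the outer datum of a free variety, whose polar set we denote by $P^\vee$.

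**6.1. Lemma.** *Let $\operatorname{rk}G=2$. The polar sets of the full hyperspherical varieties are as follows. For $d=0$ the set is empty. For $d=2$ the sets are those of Table 2. For $d=1$ there are two families, each depending on a primitive weight $\chi\in P$:*

*a) $\chi$ is minuscule and is non-trivial on at most one simple factor, and $P=\pm W\chi$.*

*b) $\chi$ is a short root of a simple factor. Then $P$ consists of all short roots of that factor, except in type $\mathsf A_2$, where it consists of two of the three pairs of roots.*

*Proof.* The case $d=0$ is a point, and the case $d=1$ is read off from Table 1. Let $d=2$. Then $V$ has no zero weight, $\dim V=\dim H+2$, and the generic stabilizer is trivial.

If $H=T$, the two pairs of weights form a basis and contain $\Phi$. This gives cases 1, 2 and 4.

Let $H$ have one pair of roots. There are three pairs of weights. The root line carries none of them or a double half-root. So $V$ is either $T^*(\mathbb C^3\otimes y)$ or $T^*\mathbb C^2\oplus T^*\mathbb C_y$, where $y$ is a character of $H$. The first has a non-trivial generic stabilizer. For the second, a weight $x$ of $\mathbb C^2$ and $y$ must form a basis, and the root of $H$ is $2x+ky$. According to which of $x$, $y$ are roots of $G$, we get cases 3, 6, 7 and 8.

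Let $H$ be of type $\mathsf A_1\times\mathsf A_1$. Up to exchanging the factors, the types of lines leave
$$2(2,1)+2(1,2),\qquad(2,2)+2(2,1),\qquad(2,3)+(2,1),\qquad(2,4).$$
Orthogonal summands of multiplicity one lie in $\mathfrak g/\mathfrak h$. So the first three modules give cases 5, 9 and 10. The last belongs to $\mathsf G_2/\mathrm{SO}_4$ and has a non-trivial generic stabilizer.

For $H$ of type $\mathsf A_2$ or $\mathsf G_2$, the number $\dim H+2$ would have to be divisible by $6$, which it is not. For type $\mathsf B_2$ the only candidate is three copies of $\mathbb C^4$, which has an anomaly. Conversely, the modules found above are anomaly-free and have trivial generic stabilizers, so all ten cases occur. ∎

In each case of Table 2 the polar lines form two $W_H$-orbits, and these are not conjugate under $W$. By (5.1), for any $\chi\in P$ the restriction $\tau_P|_{\ker\chi}$ has a polar weight if and only if $d=2$.

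**6.2. Lemma.** *Let $\operatorname{rk}G=2$ and let $M$ be free. Then $P^\vee$ is the polar set of a full hyperspherical $G^\vee$-variety with the same $d$. For $d=2$ its case is given in the last column of Table 2. Moreover, $D(M)$ has no line of type Q.*

*Proof.* We use two facts. The group $W_M$ is generated by the reflections in $\Phi^\vee\setminus P^\vee$. The $W_M$-orbits of lines in $P^\vee$ correspond to the classes of one-dimensional saturated subtori of $T_H$, and each line is $W$-conjugate to its torus. This settles $d=0$.

Let $d=1$ and let $\lambda$ generate the cocharacters of $T_H$. The only line of $D(M)$ has type A, Q or T. For A and Q, the coweight $\lambda$ is minuscule. In rank two, $\deg\nu$ is then the number of simple factors on which $\lambda$ is non-trivial. So Q is impossible, and A means that $\lambda$ is as in a). Since $\lambda$ is not a coroot, $W_M=W$ and $P^\vee=\pm W\lambda$.

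For type T, the top eigenspace of $\lambda$ in $\mathfrak g$ is the root space of $\mathfrak h$. So $\lambda$ is the coroot of a long root, that is, a short root of $G^\vee$. The lines of $P^\vee$ form a single orbit under the reflections in the remaining roots. This forces $P^\vee$ to be as in b).

Let $d=2$. The two saturated tori are the kernels of polar weights from the two orbits. In cases 1–8 they are spanned by the dual basis $x^*,y^*$. In cases 9 and 10 they are spanned by $y^*$ and $x^*-y^*$. The coroots among these are as follows:

- none in cases 1, 2, 4 and 10;
- only $x^*$ in cases 3, 6, 7 and 8;
- both in cases 5 and 9.

Except in cases 7 and 9, the two facts now determine $W_M$ and $P^\vee$ up to conjugacy, with the result given in the table. In cases 7 and 9 they show that $W_M=\{1,s\}$ for a reflection $s$. Take a polar root $\gamma$ of $G$. Then $M^{\ker\gamma}=T^*(\mathrm{SO}_3/\mathrm{SO}_2)$ has a non-trivial little Weyl group. So $s$ negates the corresponding saturated line of $\mathfrak c$, which is conjugate to $\mathbb C\gamma$. In case 7 this says that $s$ fixes the weights of $P^\vee$ which are not coroots. In case 9 it says that $s$ belongs to a long root of $G^\vee$. We obtain cases 7 and 8, respectively. ∎

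Now we can prove the counterpart of the second formula in (5.1). The rank of $G$ is again arbitrary.

**6.3. Proposition.** *For every frame $(A,F)$ we have $D^\vee(M^A)=(F,\tau^\vee|_F)$.*

*Proof.* We use induction on $\dim A$. If $\tau|_A$ has no polar weight, then $M_F$ is a point. So $F$ is maximal and Lemma 5.4 iii) applies. Otherwise let $A'\subset A$ be the kernel of a polar weight. It is saturated by Lemmas 4.2 and 5.2. Extend $F$ to a maximal chart of $M^{A'}$. By induction we may replace $M$ by $M^{A'}$. So $M$ is free and $\dim A=1$.

It suffices to compare the two characters on each line of weights. By (5.2) we may therefore localize at a hyperplane of $F$ and assume $\operatorname{rk}G=2$. By Lemma 6.2 and (5.1), $\tau^\vee|_F$ is the inner character of a full variety for the rank one group $G^\vee\langle F\rangle=(G^A)^\vee$. It has a polar weight exactly when $d(M)=2$. The character $\tau^\vee(M^A)$ is also of the form $\tau_P$ for this group. It has a polar weight exactly when $M^A$ is full, that is, when $d(M)=2$. In rank one this information determines $\tau_P$. ∎

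**6.4. Corollary.** *The saturated subtori of $T_H$ are those obtained from $T_H$ by repeatedly passing to the kernel of a polar weight of the restriction of $\tau$. The saturated subspaces of $\mathfrak c$ are obtained from $(\mathfrak c,\tau^\vee)$ in the same way.*

*Proof.* Each step preserves saturation, by Lemmas 4.2, 5.2, 5.4 and Proposition 6.3. Conversely, let $A'\subsetneq A$ be saturated. Then $(M_{A^\perp})^{A'}$ is full and free. By Lemma 5.2 ii) it has a polar weight, and this is a polar weight of $\tau|_A$ which vanishes on $A'$. Similarly, let $F'\subsetneq F$ be saturated. Then $(M_{F'})^{F^\perp}$ is full and free. By the first part it has a one-dimensional saturated torus, hence an outer polar weight. This is a polar weight of $\tau^\vee|_F$ which vanishes on $F'$. ∎

## 7. Polar sets

A finite symmetric set $P\subseteq\Xi(T)$ of primitive weights is *admissible* for $G$ if the following two conditions hold. The second is recursive.

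- For every plane $E$, the set $P\cap E$ is one of those in Lemma 6.1 for the group $G^{E^\perp}$.
- For every $\chi\in P$ we have $\tau_P|_{\ker\chi}=\tau_{\bar P}$, where $\bar P$ is admissible for $G\langle\ker\chi\rangle$.

In this section $(A,\tau)$ is the inner or the outer datum of a hyperspherical variety. In both cases we call the ambient group $G$. We write $\Psi$ for the root system of the datum and $W_\Psi$ for its Weyl group.

Then $\tau=\tau_P$, where $P$ is admissible for $G\langle A\rangle$. For inner data this follows from (5.1). For outer data it follows from (5.2), Lemmas 5.4 iii) and 6.2, and Proposition 6.3.

**7.1. Lemma.** *Let $P\subseteq\Xi(A)$ be admissible.*

*i) A plane contains at most three pairs of polar weights.*

*ii) Suppose that $\chi,\chi'\in P$ span a plane but are not a basis of its lattice. Then $\chi+\chi'$ or $\chi-\chi'$ has a negative coefficient in $\tau_P$.*

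*iii) For every closed subgroup $\Gamma\subseteq A$ we have $\deg\tau_P^\Gamma\le\dim A/\Gamma$. If equality holds, then $\Gamma$ is connected.*

*Proof.* Parts i) and ii) are read off from Lemma 6.1. Part iii) is clear if no polar weight is trivial on $\Gamma$. If $\chi\in P$ is trivial on $\Gamma$, then its line contributes exactly $1$ to the degree. Restrict to the torus $\ker\chi$ and use induction. ∎

**7.2. Lemma.** *Let $\lambda$ be a polar weight of type A, and let $\sigma\in\Psi$ with $n:=\langle\lambda,\sigma^\vee\rangle\ge2$. Then the roots in the plane spanned by $\lambda$ and $\sigma$ are $\pm\sigma$ and $\pm(2\lambda-n\sigma)$.*

*Proof.* The polar weights $\lambda$ and $\lambda-n\sigma$ are not a basis, and their difference is not a root. So their sum is a root, by Lemma 7.1 ii). It is orthogonal to $\sigma$. If the plane were of type $\mathsf B_2$ or $\mathsf G_2$, then the line of $\lambda$, which contains no root, would have at least four conjugates. ∎

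**7.3. Lemma.** *Let $\lambda$ be a polar weight of type A which is minuscule for $\Psi$ and satisfies $-\lambda\in W_\Psi\lambda$. Then $2\lambda=\beta_1+\dots+\beta_k$, where the $\beta_i$ are orthogonal roots whose span contains no other roots, and $k\in\{2,3\}$. The irreducible module with extremal weight $\lambda$ is symplectic if and only if $k=3$.*

*Proof.* Such a decomposition exists, for some $k$, by the list of self-dual minuscule weights. These are the middle exterior powers, the vector representations in types $\mathsf C$ and $\mathsf D$, the spin and half-spin representations, the weight $\varpi_7$ of $\mathsf E_7$, and sums of these over several factors.

Let $n$ be the product of the standard lifts of the $s_{\beta_i}$, and let $v$ have weight $\lambda$. Then $n^2v=(-1)^kv$. So every invariant bilinear form $\omega$ satisfies
$$\omega(v,nv)=(-1)^k\omega(nv,v).\tag{7.1}$$
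Hence the module is symplectic exactly when $k$ is odd.

We have $k\ge2$ because $\lambda$ has type A. All weights $\frac12\sum\pm\beta_i$ are polar. Lemma 7.1 iii) gives $2^{k-1}-k\le k$, so $k\le4$. Suppose that $k=4$. Then the part of $\tau$ in the span of the $\beta_i$ consists of these eight pairs minus $\sum[\beta_i]$. Let $\Gamma$ be the common kernel of $\lambda$ and of $\beta_1+\beta_j$ for $j=2,3,4$. Then $\deg\tau^\Gamma=4=\dim A/\Gamma$. But $\beta_1$ restricts to a character of order two of $\Gamma$, a contradiction. ∎

**7.4. Lemma.** *Let $x$ be a half-root. Let $\Sigma$ be the set of all $y$ such that $x,y$ are the basis of a plane as in case 10 of Table 2. For $y\in\Sigma$, the irreducible module with extremal weight $x+y$ is symplectic and does not depend on $y$. Its weights are $W_\Psi(x+y)\cup W_\Psi x$, each with multiplicity one.*

*Proof.* Let $y,y'\in\Sigma$ be non-proportional. They are roots of $G\langle\ker x\rangle$ and polar weights of $\tau|_{\ker x}$, and their reflections preserve $\tau|_{\ker x}$. By Lemma 6.1, either they are short roots in a plane of type $\mathsf B_2$ or $\mathsf G_2$, or they span a plane as in case 4.

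Assume the latter. Let $E$ be the span of $x,y,y'$, and consider the roots of $G\langle A\rangle$ in $E$. The root $2x$ is divisible by two, so it is a long root in a component of type $\mathsf C_m$. The roots orthogonal to it are $\pm y$ and $\pm y'$, and these are primitive. So $m=1$ and there are no further roots. Lemma 7.1 iii) now gives
$$\tau_E=2[x]+[x+y]+[x-y]+[x+y']+[x-y']-[2x]-[y]-[y'].$$
The restriction to $\ker(x+y)$ is $[x]+[x+y']+[x-y']-[y']$. This contradicts Lemma 7.1 ii).

So $y$ and $y'$ are short roots in a plane of type $\mathsf B_2$ or $\mathsf G_2$. The non-polar roots in a plane are additively closed, so the long roots also belong to $\Psi$. Hence $\Sigma$ lies in a single component $\Psi_1$ of the system of roots in $\Psi$ orthogonal to $x$. It is stable under the Weyl group of $\Psi_1$, so it is the set of short roots of $\Psi_1$. No two of these span a plane of type $\mathsf A_2$. Thus $\Psi_1$ has type $\mathsf B_n$ with $n\ge1$, or type $\mathsf G_2$.

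The component of $2x$ in $\Psi$ has type $\mathsf C_m$. If it contains $\Psi_1$, then $m=3$ and the module is $\Lambda^3_0\mathbb C^6$. Otherwise the module is $\mathbb C^{2m}\otimes\mathbb C^{2n+1}$ or $\mathbb C^{2m}\otimes\mathbb C^7$. ∎

## 8. The dual variety

**8.1. Proposition.** *Let $(A,\tau)$ be an inner or an outer datum. Then $Q$ contains a connected reductive subgroup with maximal torus $A$ and root system $\Psi$. It is unique up to conjugation by $Z_Q(A)$.*

*Proof.* Let $\sigma\ne\sigma'$ be simple roots of $\Psi$. We claim that $\lambda=\sigma-\sigma'$ is not a weight of $\mathfrak q$. Otherwise it occurs in $\nu$. Its line contains no root, so it is polar of type A. Since $\langle\lambda,\sigma^\vee\rangle\ge2$, Lemma 7.2 shows that $\sigma\perp\sigma'$ and that $2\lambda-2\sigma=-2\sigma'$ is a root. This is absurd.

Choose an $\mathfrak{sl}_2$-triple in $\mathfrak q$ for each simple root, by Lemma 5.2 or 5.4. The claim gives $[e_\sigma,f_{\sigma'}]=0$. The remaining Serre relations hold automatically in a finite-dimensional Lie algebra. This proves existence.

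For uniqueness we argue as in [KS, §7]. The group $Z_Q(A)^\circ$ is a maximal torus of $Q$, because $e$ is principal in $Z_G(A)$. Consider the roots of $Q$ which restrict to simple roots of $\Psi$. They lie in an open half-space, and no difference of two of them is a root. So they are linearly independent. For any subgroup as required, $\mathfrak{sl}_2$-theory gives $[\mathfrak q^A,e_\sigma]=\mathfrak q_\sigma$. Thus $e_\sigma$ has a non-zero component in every root space over $\sigma$. Hence any two systems $(e_\sigma)$ are conjugate under $Z_Q(A)^\circ$. Finally, $e_\sigma$ and the coroot determine $f_\sigma$. ∎

**8.2. Corollary.** *A hyperspherical variety is determined by its inner datum.*

*Proof.* The datum determines $e$ by Lemma 5.2, then $H$ by Proposition 8.1, and then $S$ by (3.1). ∎

Now apply Proposition 8.1 to $D^\vee(M)$. We get a principal nilpotent element $e^\vee$ of $L^\vee$ and a subgroup $H^\vee\subseteq G^\vee$. Note that $H^\vee$ is not the Langlands dual of $H$. In view of (3.1), the third member of the dual triple must have the character
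$$\theta:=\tau^\vee-\nu+2\sum_{\sigma\in\Psi/\pm}[\sigma].$$
On a line of type A this is $0$ or $[\lambda]$. On a line of type T it is $(2-k)[\varepsilon]$. On all other lines it vanishes. To see that $\theta$ belongs to a symplectic module, we need one more geometric fact.

**8.3. Lemma.** *Let $\lambda$ be a weight of $\theta$ of type A. Suppose that it lies in a plane $E$ whose roots form a system of type $\mathsf A_1\times\mathsf A_1$. Then $E$ is as in case 10 of Table 2, and its half-roots occur in $\theta$.*

*Proof.* By (5.2) we may assume that $\dim\mathfrak c=2$. Then $-1\in W_M$; let $w\in W$ represent it. The line $F=\ker\lambda$ is saturated. Choose a frame $(A,F)$ and a maximal cochart $T_H\supseteq A$.

Since $\lambda$ does not occur in $\nu$, we have $M_F=T^*\mathbb C$ and $W(F)=W(\mathfrak c)$. So $\tau|_A$ has a single pair $\pm\eta$ of polar weights, and $\eta$ spans $\mathfrak c/F$. Moreover:
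$$\text{an element of $W$ which is $-1$ on $F$ is $-1$ on $\mathfrak c$.}\tag{8.1}$$
In particular, $F$ contains no root of $G$, so $W(A)=1$. Since $M_F$ has only one maximal cochart, the frame is unique, and so is its extension $T_H$. Both are therefore fixed by $w$. Thus $w$ induces an element of $W_H$.

Suppose that $T_H=A$. Then $W_H$ preserves the pair $\pm\eta$, and $w\eta=-\eta$. So $\eta$ lies on a root line of $H$, which must have type Q. This line persists in the free variety $M^{T_0}$, whose group has rank two. That contradicts Lemma 6.2.

So $M$ is full and $A=\ker\chi$ for a polar weight $\chi$ which spans $F$. As $F$ contains no root, $\chi$ is a weight of $S$ of multiplicity one. Also $-\chi=w\chi\in W_H\chi$.

Suppose that $\chi$ is minuscule for $H$. Apply Lemma 7.3 to $D(M)$. Since $S$ is symplectic, (7.1) gives $2\chi=\beta_1+\beta_2+\beta_3$. Let $E'$ be the span of the $\beta_i$. By (8.1), applied to $s_{\beta_1}s_{\beta_2}s_{\beta_3}$, it contains $\mathfrak c$. Lemma 5.2 ii), applied to $M^{E'^\perp}$, gives $\deg\tau_{E'}\le\dim\mathfrak c=2$. So, counted with multiplicity, $E'$ contains at most one polar pair besides the four pairs $\frac12\sum\pm\beta_i$. Such a pair would be stable under all $s_{\beta_i}$. It would then lie on a root line and have multiplicity two. So there is none, and $\tau_{E'}|_A=0$. This is impossible, since $\eta\in E'/F$.

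Thus $\chi$ is not minuscule. By Lemma 6.1 it is the weight $x+y$ of a plane $E'$ as in case 10. The character $\tau_{E'}|_A$ has a polar weight, so $E'=\mathfrak c$. Hence $M^{T_0}$ is case 10. By Lemma 6.2, so is $E$.

The two classes of saturated lines in $\mathfrak c$ correspond to the tori $\ker\chi$ and $\ker x$. So the line of type T belongs to $\ker x$. Its local model is in one of the rows 4–8 and has inner character $\tau|_{\ker x}$. This character is invariant under $s_y$, and the root $y$ is polar for it. In rows 6–8, no reflection in a root outside $H$ normalizes $H$. So we are in row 4 or 5, where $k\le1$. ∎

**8.4. Proposition.** *There is a symplectic $H^\vee$-module $S^\vee$ without zero weight whose character is $\theta$.*

*Proof.* Decompose $\theta$ into $W_M$-orbits. Consider an orbit of type A which is not minuscule. By Lemmas 7.2 and 8.3 it is the orbit of a weight $x+y$ as in Lemma 7.4, and $x$ occurs in $\theta$. Together with one copy of $W_Mx$ it forms the character of a symplectic module. By Lemma 7.4, different orbits of this kind use different orbits $W_Mx$.

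Each remaining orbit of half-roots is the character of the standard module of a symplectic factor. A minuscule orbit which is not self-dual combines with its negative to give a module $U\oplus U^*$. To a self-dual minuscule orbit of type A we apply Lemma 7.3. The case $k=2$ is excluded by Lemma 8.3, since the weights of type A in case 10 are not minuscule. So this orbit also belongs to a symplectic module. ∎

**8.5. Theorem.** *Let $M$ be a hyperspherical $G$-variety. Then the model $M^\vee$ of $(H^\vee,e^\vee,S^\vee)$ is a hyperspherical $G^\vee$-variety. It is the only one with $D(M^\vee)=D^\vee(M)$.*

*Proof.* The group $H^\vee$ is connected. The virtual module $\mathcal T$ of $M^\vee$ has character $\tau^\vee$, and its zero weight has multiplicity $\operatorname{rk}G-2\dim\mathfrak c$.

The index for a root $\sigma$ is the sum of $\langle\lambda,\sigma^\vee\rangle^2$ over the terms $[\lambda]$ of $\tau^\vee$. The terms which are moved by $s_\sigma$ contribute in equal pairs. The line of $\sigma$ contributes an even number, by Definition 5.1. So $M^\vee$ is anomaly-free, and Lemma 3.3 applies to it.

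Let $K$ be the generic stabilizer of $M^\vee$, let $L'$ be the Levi subgroup of that lemma, and let $T_K$ be a maximal torus of $K$. Every component of $K$ contains an element $z$ which is central in $L'$. Let $\Gamma$ be the group generated by $T_K$ and $z$. The centralizer of $T_K$ in $H^\vee$ is connected, so we may assume that $\Gamma$ lies in the maximal torus $\mathfrak c$ of $H^\vee$. By Lemma 3.3,
$$\dim\mathcal T^\Gamma=\operatorname{rk}G-2\dim\Gamma+c,\qquad\text{that is,}\qquad\deg(\tau^\vee)^\Gamma=\dim\mathfrak c/\Gamma+c/2 .$$
Lemma 7.1 iii) shows that $c=0$ and that $\Gamma$ is connected. So $M^\vee$ is coisotropic and $K$ is connected. Uniqueness is Corollary 8.2. ∎

## 9. Biduality

Put $N=M^\vee$. Fix a maximal chart of $M$ and a maximal cochart of $N$, both on $\mathfrak c$, for which $D^\vee(M)=D(N)$. Every subspace $F\subseteq\mathfrak c$ is then a chart of $M$ and a cochart of $N$. By Corollary 6.4 it is saturated for $M$ if and only if it is saturated for $N$. By (5.1), (5.2) and Proposition 6.3,
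$$(M_F)^\vee=N^F,\qquad\text{and}\qquad(M^{F^\perp})^\vee=N_{F^\perp}\ \text{ for saturated }F.\tag{9.1}$$

Assume for now that $M$ is full. Then $N$ is free. Let $\kappa$ be a maximal cochart of $M$ and $\kappa'$ a maximal chart of $N$. They define polar sets $P,P'\subseteq\Xi(T)$, and we have to show that these are conjugate. For the induction we also keep track of their position relative to $\mathfrak c$.

We say that $\kappa$ is *linked* to a saturated subspace $F\subseteq\mathfrak c$ if $\kappa|_{F^\perp}$ and $F$ come from one frame of $M$. By Lemmas 4.1 and 4.2, the $\kappa$ which are linked to $F$ form one orbit of $W(F)\times W(F^\perp)$. For $\chi\in P$ put
$$\varphi(\chi):=\{w\chi\mid w\in W,\ w\chi\in\mathfrak c,\ w\kappa\text{ is linked to }\mathbb Cw\chi\}.$$
Let $\Lambda$ be the set of primitive generators of the saturated lines in $\mathfrak c$. The same two lemmas give the following properties. In both of them a sign is to be allowed if $\mathbb C\chi$ contains a root of $G$.

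1. The set $\varphi(\chi)$ is one $W_M$-orbit in $\Lambda$.
2. Every element of $\Lambda$ lies in some $\varphi(\chi)$, and these $\chi$ form one orbit of the Weyl group of $\Phi\setminus P$.

Using frames of $N$, we define links for $\kappa'$ and a map $\varphi'$ on $P'$ in the same way. They have the same properties. In particular, $WP=W\Lambda=WP'$. We say that $\kappa$ and $\kappa'$ *match* if $P=P'$ and $\varphi=\varphi'$.

**9.1. Proposition.** *If $M$ is full, then a matching pair exists.*

*Proof.* Call $\chi\in P$ *rigid* if $W\chi\cap P$ is a single $W_H$-orbit, up to sign if $\mathbb C\chi$ contains a root. For such a weight, $\varphi(\chi)=W\chi\cap\Lambda$. So if $P=P'$, then $\varphi$ and $\varphi'$ agree on all rigid weights.

We use induction on $\operatorname{rk}G$. For $\chi\in\Lambda$ and $F=\mathbb C\chi$, the induction hypothesis provides a matching pair $\bar\kappa,\bar\kappa'$ for $M_F$ and $N^F$. Extend it to a pair $\kappa,\kappa'$. Then
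$$\kappa\text{ and }\kappa'\text{ are linked to }F,\qquad\chi\in P\cap P',\qquad\tau_P|_{\ker\chi}=\tau_{P'}|_{\ker\chi}.\tag{9.2}$$

*Case 1: $\Lambda$ contains no root.* Then $P$ and $P'$ are $W$-stable. So they are equal, and all weights are rigid.

*Case 2: $\Lambda$ is a non-empty set of roots.* Then $M=T^*(G/H)$ and $N^\vee=T^*(G/H')$, where $H$ and $H'$ are spherical subgroups containing $T$. By (9.2) and Corollary 6.4, the two varieties have a minimal saturated torus in common. So their spaces $\mathfrak c$ are conjugate.

We may assume that $G$ is simple. By [Kr], a spherical subgroup of maximal rank is symmetric, or it gives one of
$$\mathrm{SO}_{2n+1}/\mathrm{GL}_n,\qquad\mathrm{Sp}_{2n}/(\mathbb G_m\times\mathrm{Sp}_{2n-2})\ \ (n\ge3),\qquad\mathsf G_2/\mathrm{SL}_3 .$$
For a symmetric subgroup, $\mathfrak c$ determines the Satake diagram and hence the conjugacy class. The first exception shares its $\mathfrak c$ only with the split symmetric space, whose generic stabilizer is disconnected. The other two share it with no symmetric space. So $H$ and $H'$ are conjugate. For all these spaces, the roots outside $H$ of a given length are $W_H$-conjugate up to sign. So all weights are rigid.

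*Case 3: $\operatorname{rk}G=2$, and $\Lambda$ contains both roots and non-roots.* Then $P$ is one of the cases 2, 6, 7, 9 of Table 2. By Lemma 6.2, applied twice, $P'$ is the same case. Since $WP=WP'$, we can arrange that $P=P'$. The only non-rigid weights are the non-roots in case 6 with $k\ne0$. There $\varphi'(x)=\pm\varphi(x)$, and the sign can be changed by applying $-1\in W$ to $\kappa'$.

*Case 4: $\operatorname{rk}G\ge3$, and some $\chi\in\Lambda$ is not a root.* Choose $\kappa,\kappa'$ as in (9.2). Every weight lies in a plane $E$ through $\chi$. So it suffices to show that $(P,\varphi)$ and $(P',\varphi')$ agree on each such plane.

Suppose that $E/F$ contains no polar weight of $\tau_P|_{\ker\chi}$. Then $P\cap E$ and $P'\cap E$ are both as in Lemma 6.1 a). So both equal $\pm W(E^\perp)\chi$, and $W(E^\perp)$ fixes $\kappa$ and $\kappa'$. The sets $\varphi(\chi)$ and $\varphi'(\chi)$ both contain $\chi$, so they are equal. Hence $\varphi=\varphi'$ on $E$.

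Now suppose that $E/F$ contains a polar weight. Since $\bar\kappa$ and $\bar\kappa'$ match, there is $w\in W(F)$ such that $w\bar\kappa$ and $w\bar\kappa'$ are both linked to $wE/F$. After applying $w$ to $\kappa$, $\kappa'$ and $E$, we may assume $w=1$. The two links are frames of $M$ and $N$ over $E$. By (9.1) they yield a dual pair $M^{E^\perp}$, $N_{E^\perp}$ for groups of rank two. We regard $\kappa$ as a maximal cochart of the first and $\kappa'$ as a maximal chart of the second. Both are still linked to $F$, because the two localizations commute.

By induction there is $u\in W(E^\perp)$ such that $u\kappa$ and $\kappa'$ match for this pair. Then $u\kappa$ is also linked to $F$. So we may take $u$ to be a product of reflections $s_\beta$, where $\beta\in E$ is proportional or orthogonal to $\chi$.

If $\beta\notin P$, then $s_\beta$ fixes $\kappa$. If $\beta\in P$, then $\beta\perp\chi$, since $\chi$ is not a root. By Table 2 this happens only in cases 2 and 6 with $k=0$. There $P\cap E=\{\pm\chi,\pm\beta\}$, and $s_\beta$ preserves this set together with its map $\varphi$. So $\kappa$ and $\kappa'$ themselves match for the rank two pair.

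Hence $P\cap E=P'\cap E$. Frames of a localization are frames of the original variety, so $\varphi$ and $\varphi'$ intersect at every weight of $P\cap E$. By property 1 they are equal. ∎

**9.2. Theorem.** *Every hyperspherical $G$-variety $M$ satisfies $D^\vee(M^\vee)=D(M)$ up to $W$, and hence $M^{\vee\vee}\cong M$. Thus $M\mapsto M^\vee$ is a bijection between the isomorphism classes of hyperspherical $G$-varieties and those of hyperspherical $G^\vee$-varieties.*

*Proof.* A maximal cochart $T_H$ is saturated. Choose it so that it forms a frame with a subspace $F\subseteq\mathfrak c$. Then $M_F$ is full, with inner datum $(T_H,\tau)$. By (9.1) and Proposition 9.1, this is also the outer datum of $N^F$. The torus $F$ is a minimal saturated torus for $N$. So Lemma 5.4 iii) gives $D^\vee(N)=(T_H,\tau)$. Now apply Corollary 8.2. ∎

**9.3. Corollary.** *We have $M/\!/G\cong\mathfrak h^\vee/\!/H^\vee$ and $M^\vee/\!/G^\vee\cong\mathfrak h/\!/H$. The generic stabilizer of $M^\vee$ is the Langlands dual of $Z_G(T_H)/T_H$. For all subspaces $F\subseteq\mathfrak c$ and all subtori $A\subseteq T_H$,*
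$$(M_F)^\vee=(M^\vee)^F\qquad\text{and}\qquad(M^A)^\vee=(M^\vee)_A .$$

## 10. Concluding remarks

Let $X$ be a smooth affine spherical variety such that $M=T^*X$ is hyperspherical. By [Kn1], $\mathfrak c$ is spanned by the weights of $X$, the group $W_M$ is the little Weyl group $W_X$, and $L$ is the Levi subgroup attached to $X$.

Each $B$-stable prime divisor $D$ defines a linear form $v_D$ on $\mathfrak c$. As in [BZSV, §4], a color has *even sphere type* if it comes from a color of a quotient $X^\circ P/R(P)$ which is isomorphic to $\mathrm{SO}_{2n+1}/\mathrm{SO}_{2n}$ with $n\ge1$, or to $\mathsf G_2/\mathrm{SL}_3$. Here $X^\circ$ is the open $B$-orbit and $P\supseteq B$ is a parabolic subgroup. The module $S_X$ of [BZSV] is built from these colors and the $G$-stable divisors.

**10.1. Proposition.** *The group $H^\vee$ is conjugate to the image of the dual group of [KS]. The weights of $S^\vee$ are the $W_X$-conjugates of the forms $\pm v_D$, where $D$ is $G$-stable or is a color of even sphere type.*

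*Proof.* By [KS, §9], the image of a very adapted homomorphism is a subgroup of $Q$ with maximal torus $\mathfrak c$ and Weyl group $W_X$. Its roots occur in $\nu$, which determines them except on the lines of type T. On such a line the coroot of $2\varepsilon$ is a root of $G$. It is therefore primitive in the root lattice, which is the normalization of [KS]. Now Proposition 8.1 gives the first assertion.

Let $\mathcal C$ be the cone spanned by the weights of the $B$-eigenfunctions $f\in\mathbb C[X]$. If $f$ has weight $\xi$, then the covectors $d\log f$ lie over $\xi$. The local model of $M$ at $\xi$ is $T^*X_\xi$, where $X_\xi$ is the slice in $\{f\ne0\}$ given by the local structure theorem [Kn4, §3].

Take $\xi$ generic in a facet of $\mathcal C$. By Table 1, a weight of $S^\vee$ vanishes on this facet exactly when $X_\xi$ is induced from $\mathbb C$ or from an even sphere. That weight is then $\pm v_D$ for a $B$-stable divisor $D$ meeting $X_\xi$. In the first case $v_D$ is not proportional to the restriction of a coroot. So $D$ is $G$-stable or is a color with $n=1$.

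Next we show that every saturated hyperplane $F$ is conjugate to the span of a facet. This is clear if $\dim\mathfrak c=1$. Otherwise, by localization and induction, it suffices to find a non-zero rational point of $\mathcal C$ in a conjugate of $F$. A frame over $F$ has $Z=T^*Y$, where $Y$ is a component of the fixed point set of $A$ in $X$, and $\dim Y>0$. The Kähler moment map of $X$ has a compact zero fiber. So it takes a non-zero rational value at some $y\in Y$. By the Mumford–Ness theorem (see [Sj, §4]) there is an eigenfunction $f$ of non-zero weight, for a Borel subgroup containing $A$, with $f(y)\ne0$. Then $d\log f(y)\in Z$, so this weight lies in a conjugate of $F$. Thus all weights of $S^\vee$ have the stated form.

Conversely, a $G$-stable divisor defines a facet at which $X_\xi$ is induced from $\mathbb C$. For an even sphere of dimension greater than two, the dual Levi subalgebra shows that the line of $v_D$ has type T with $k=1$.

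Finally, let $D,D'$ be the two colors moved by a simple root $\alpha$. Then $v_D(\alpha)=1$ and $v_{D'}=-s_\alpha v_D$. For rational eigenfunctions $f$ with $v_D(f)=0$, the covectors $d\log f$ at a generic point of $D$ are fixed by a torus of dimension $\dim T_0+1$. So $v_D$ is polar. If a coroot $\beta^\vee$ restricts to a positive multiple of $v_D$, then $\beta$ and $-s_\alpha\beta$ are both positive. Hence $\beta=\alpha$ and the multiple is $2v_D$. So $v_D$ does not occur in $\nu$, and it occurs in $\theta$. ∎

**10.2. Example.** Let $G=\mathrm{GL}_8$, $H=\mathrm{SL}_6\times\mathrm{GL}_2$, $e=0$ and $S=\Lambda^3\mathbb C^6$. Up to central modifications, this is the one case for a simple group whose dual is not computed in [TWZ, §2.2]. It is conjectured there to be self-dual.

Taking generic stabilizers summand by summand in $V$, one finds the torus $\mathrm{diag}(t,t,t,t,t,t,t^{-2},t^{-2})$, up to the order of the entries. So $e^\vee=0$, and $\mathfrak c$ is a maximal torus of
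$$H'=\{(g,g')\in\mathrm{GL}_6\times\mathrm{GL}_2\mid\det g=(\det g')^2\}.$$
The normalizer of $\mathfrak c$ in $W$ is the Weyl group of $H'$, so $H^\vee\subseteq H'$. Equality holds because $H^\vee$ is spherical. By Corollary 9.3, the generic stabilizer of $M^\vee$ is a one-dimensional torus. So $\dim M^\vee=70$ and $\dim S^\vee=20$. If $\mathrm{SL}_6$ acted on $S^\vee$ trivially or through $T^*\mathbb C^6$, the generic stabilizer would contain $\mathrm{SL}_3$. Hence $S^\vee=\Lambda^3\mathbb C^6\otimes(\det g')^{-1}$, in agreement with the conjecture.

**10.3. Remark.** The anomaly condition of [BZSV] asks that the equivariant class $c_2(TM)$ be the square of an integral class modulo $2$. It implies ours. The module $\mathbb C^6\otimes\mathbb C^2$ of $(\mathrm{SO}_6\times\mathrm{SL}_2)/\{\pm1\}$ satisfies our condition but not the stronger one. Its dual has $S^\vee=0$ and an even $e^\vee$, so it satisfies both. This is why we use the weaker condition.

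## 11. Tables

In Table 1, groups are given up to isogeny and up to factors which act trivially. The column $\mathfrak u^\vee$ lists the dimensions of the irreducible summands under a principal $\mathfrak{sl}_2$ of $L^\vee$; an entry $0$ is to be omitted. A semicolon separates the weight $\varepsilon$ from the weight $2\varepsilon$. In rows 9 and 10 the center may act by scalars, and it must do so for $T^*\mathbb C$.

| | $M$ | $[L,L]$ | $\mathfrak u^\vee$ | type |
|---|---|---|---|---|
| 1 | $G=\mathrm{SL}_2$, $H=1$, $e\ne0$ | – | $1$ | W |
| 2 | $T^*(\mathrm{SO}_{2n}/\mathrm{SO}_{2n-1})$, $n\ge2$ | $\mathsf D_{n-1}$ | $2n-3,\ 1$ | D |
| 3 | $T^*(\mathrm{Spin}_7/\mathsf G_2)$ | $\mathsf A_2$ | $5,\ 1$ | D |
| 4 | $T^*(\mathrm{SO}_{2n+1}/\mathrm{SO}_{2n})$, $n\ge1$ | $\mathsf B_{n-1}$ | $2n-2;\ 1$ | T |
| 5 | $T^*(\mathsf G_2/\mathrm{SL}_3)$ | $\mathsf A_1$ | $4;\ 1$ | T |
| 6 | $T^*(\mathrm{SL}_{n+1}/\mathrm{GL}_n)$, $n\ge2$ | $\mathsf A_{n-2}$ | $n-1,\ n-1;\ 1$ | T |
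| 7 | $T^*(\mathrm{Sp}_{2n}/(\mathrm{Sp}_2\times\mathrm{Sp}_{2n-2}))$, $n\ge3$ | $\mathsf A_1\times\mathsf C_{n-2}$ | $2n-2,\ 2n-4;\ 1$ | T |
| 8 | $T^*(\mathsf F_4/\mathrm{Spin}_9)$ | $\mathsf B_3$ | $10,\ 4;\ 1$ | T |
| 9 | $\mathrm{SL}_n$ on $T^*\mathbb C^n$, $n\ge1$ | $\mathsf A_{n-2}$ | $n-1$ | A |
| 10 | $\mathrm{Sp}_{2n}$ on $T^*\mathbb C^{2n}$, $n\ge2$ | $\mathsf C_{n-1}$ | $2n-1$ | A |
| 11 | $\mathrm{SL}_2\times\mathrm{SO}_{2n}$ on $\mathbb C^2\otimes\mathbb C^{2n}$, $n\ge2$ | $\mathsf D_{n-1}$ | $2n-3,\ 1,\ 1$ | Q |
| 12 | $\mathrm{SL}_2\times\mathrm{Spin}_7$ on $\mathbb C^2\otimes\mathbb C^8$ | $\mathsf A_2$ | $5,\ 1,\ 1$ | Q |
| 13 | $\mathrm{SL}_6$ on $\Lambda^3\mathbb C^6$ | $\mathsf A_2\times\mathsf A_2$ | $5,\ 3,\ 1$ | Q |
| 14 | $\mathrm{Spin}_{11}$ on $\mathbb C^{32}$ | $\mathsf A_4$ | $9,\ 5,\ 1$ | Q |
| 15 | $\mathrm{Spin}_{12}$ on $\mathbb C^{32}$ | $\mathsf A_5$ | $9,\ 5,\ 1$ | Q |
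| 16 | $\mathsf E_7$ on $\mathbb C^{56}$ | $\mathsf E_6$ | $17,\ 9,\ 1$ | Q |

*Table 1. Hyperspherical varieties with $\dim\mathfrak c=1$.*

In Table 2, $x,y$ is a basis of $\Xi(T)$ with dual basis $x^*,y^*$, and $k\in\mathbb Z$. Roots and weights are listed up to sign. The roots of $H$ are $\Phi\setminus P$.

| | $G$ | $\Phi$ | $P$ | dual |
|---|---|---|---|---|
| 1 | $T$ | – | $x,\ y$ | 1 |
| 2 | coroot $2x^*+ky^*$ | $x$ | $x,\ y$ | 3 |
| 3 | coroot $x^*$ | $2x+ky$ | $x,\ x+ky,\ y$ | 2 |
| 4 | $\mathrm{PGL}_2\times\mathrm{PGL}_2$ | $x,\ y$ | $x,\ y$ | 5 |
| 5 | $\mathrm{SL}_2\times\mathrm{SL}_2$ | $2x,\ 2y$ | $x,\ y$ | 4 |
| 6 | coroots $x^*,\ 2y^*-kx^*$ | $2x+ky,\ y$ | $x,\ x+ky,\ y$ | 6 |
| 7 | $\mathrm{PGL}_3$ ($k=1$), $\mathrm{SL}_3$ ($k=3$) | $x,\ x+ky,\ 2x+ky$ | $x,\ x+ky,\ y$ | 7 |
| 8 | $\mathrm{SO}_5$ | $x,\ x+y,\ y,\ 2x+y$ | $x,\ x+y,\ y$ | 9 |
| 9 | $\mathrm{Sp}_4$ | $2x,\ 2y,\ x\pm y$ | $x,\ x\pm y$ | 8 |
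| 10 | $\mathrm{SL}_2\times\mathrm{PGL}_2$ | $2x,\ y$ | $x,\ x\pm y$ | 10 |

*Table 2. Full and free hyperspherical varieties for groups of rank two.*
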